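\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjB}{Conjecture B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ps}[1]{[[#1]]}
\newcommand{\WK}{WK^{\text{\'et}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
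\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\numberwithin{equation}{section}

\begin{document}
\title{On the pseudo-nullity of fine Selmer groups and \'etale wild kernels in $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize\noindent
Let $E/\Q$ be an elliptic curve without complex multiplication and $p$ an odd prime. We prove Conjecture B of Coates and Sujatha for $E$ over almost all false Tate extensions. That is, if the dual fine Selmer group over $\Q(\mu_{p^\infty})$ is finitely generated over $\Zp$, as the conjecture assumes, then the one over $\Q(\mu_{p^\infty},m^{1/p^\infty})$ is pseudo-null for a set of integers $m$ of natural density one. The same holds for multi-false-Tate extensions. The rank of $E$ and its reduction at $p$ are arbitrary. We also prove the noncommutative analogue of Greenberg's conjecture for the $5$-division tower of the elliptic curves of conductor $11$, and deduce an unconditional bound for the \'etale wild kernels in that tower.
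\end{abstract}

\section{Introduction}

We fix an odd prime $p$. A Galois extension $L/F$ of a number field is \emph{admissible} if it contains the cyclotomic $\Zp$-extension $F^{\rm cyc}$, is unramified outside finitely many primes, and has as Galois group a torsion-free pro-$p$ $p$-adic Lie group. Write $X'(L)$ for the Galois group of the maximal unramified abelian pro-$p$ extension of $L$ in which the primes above $p$ split completely. Greenberg's conjecture and its noncommutative analogues concern the pseudo-nullity of $X'(L)$; see \cite{HS}. In \cite{Lim}, Lim regards the \'etale wild kernels $\WK_{2i}$ as duals of fine Selmer groups, and shows that this pseudo-nullity restricts their growth in $L$. His two basic noncommutative cases are false Tate extensions and division towers of elliptic curves. What is missing in both is the pseudo-nullity itself.

The central conjecture on the pseudo-nullity of fine Selmer groups is due to Coates and Sujatha \cite{CS}. For an elliptic curve $E/F$, let $Y(E/L)$ be the Pontryagin dual of the group of everywhere locally trivial classes in $H^1(L,E[p^\infty])$. Their Conjecture A says that $Y(E/F^{\rm cyc})$ is finitely generated over $\Zp$.

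\begin{conjB}
Suppose that Conjecture A holds for $E$ over $F$. If $L/F$ is admissible of dimension at least $2$, then $Y(E/L)$ is pseudo-null over $\Zp\ps{\Gal(L/F)}$.
\end{conjB}

For $L=F(E[p^\infty])$ this is equivalent to the pseudo-nullity of $X'(L)$. The known evidence consists of examples and criteria which can be checked for individual curves \cite{Bh,LP,Oc,Shk}, of results passing pseudo-nullity up a tower or along a Hida family \cite{Jha,Lim15}, and of results for curves with complex multiplication whose cyclotomic fine Selmer group is finite \cite{KNS}. For class groups, Sharifi \cite{Sh08} treated $\Q(\mu_{p^\infty},p^{1/p^\infty})$ for $p<1000$ by computing cup products. To our knowledge, the conjecture has not previously been proved for almost all members of a family of noncommutative extensions. Our main result does this for every non-CM curve over $\Q$ and every odd $p$.

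\begin{theorem}\label{main}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $r\geq1$. Suppose that Conjecture A holds for $E$ over $\Q(\mu_p)$. Then, for a set of tuples of positive integers $(m_1,\dots,m_r)$ of natural density one, $Y(E/L)$ is pseudo-null over $\Zp\ps{\Gal(L/\Q(\mu_p))}$, where
\[ L=\Q\big(\mu_{p^\infty},m_1^{1/p^\infty},\dots,m_r^{1/p^\infty}\big).\]
\end{theorem}

Density is measured in the cubes $[1,X]^r$. The only hypothesis is the one contained in Conjecture B. It is known when $E$ has a rational $p$-isogeny, by \cite[Theorem 3.4]{CS} and the theorem of Ferrero and Washington \cite{FW}. The module $Y(E/\Q(\mu_{p^\infty}))$ need not be small; it is infinite as soon as $E(\Q)$ has rank at least two.

Our second result concerns a division tower. The curve $X_1(11)$ at $p=5$ is a test case which was left undecided in \cite[Section 4]{CS}.

\begin{theorem}\label{eleven}
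Let $p=5$, $F=\Q(\mu_5)$, $F_n=\Q(X_0(11)[5^{n+1}])$ and $F_\infty=\bigcup_nF_n$. Then $X'(F_\infty)$ is pseudo-null, and Conjecture B holds over $F_\infty/F$ for the three elliptic curves over $\Q$ of conductor $11$. Moreover, for every $i\geq1$,
\[ \ord_5\big|\WK_{2i}(F_n)[5^n]\big|=O(n5^{2n}).\]
\end{theorem}

For comparison, the bound which \cite[Corollary 5.8]{Lim} derives from the assumption of pseudo-nullity is $O(5^{3n})$.

We describe the proof of Theorem \ref{main} for $r=1$. If pseudo-nullity fails, then some twist of $V_pE$ has cohomology classes, trivial at $p$, which deform to every order in the direction of the Kummer class of $m$. That Massey products govern such deformations is an idea of Sharifi \cite{Sh07}, developed further in \cite{LLSWW,RS}. There are two difficulties. First, the primes dividing $m$ could create new classes, and a typical $m$ has unboundedly many prime factors. Using the six exponentials theorem and an effective Chebotarev theorem, we show that large primes rarely do so. This leaves finitely many twists. For each of them, the obstructions to deforming form a matrix of polynomials in the Kummer class, and the second difficulty is to prove that it has full rank for almost all $m$. Only the multilinear terms of its minors are accessible through Frobenius elements. We show that these terms are nonzero by combining a reciprocity computation with Pouzet's theorem on set algebras \cite{Po}. We then exchange prime factors of $m$ for nearby primes, as in Smith's work on Selmer groups \cite{Sm}, and apply a polynomial Littlewood--Offord inequality.

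Sections \ref{alg} and \ref{arith} contain the algebraic and arithmetic preliminaries. The two difficulties are dealt with in Sections \ref{deficient} and \ref{deform}, and Theorem \ref{main} is proved in Section \ref{proof}. Section \ref{examples} proves Theorem \ref{eleven} and indicates the limits of the method.

\section{Algebraic preliminaries}\label{alg}

Put $\Ga=\Zp^\times$. A \emph{character} is a continuous homomorphism $\chi:\Ga\to\overline{\Q}_p^\times$, and $\ep$ is the identity character. The letter $k$ denotes a sufficiently large finite extension of $\Qp$. We write $|\cdot|$ for the absolute value on $\overline\Q_p$ with $|p|=1/p$, $\log$ for the $p$-adic logarithm, and $\ln$ for the real one.

\subsection{Iwasawa modules}

Let $G$ be a torsion-free pro-$p$ $p$-adic Lie group. A finitely generated $\Zp\ps G$-module $M$ is \emph{pseudo-null} if $\Ext^j_{\Zp\ps G}(M,\Zp\ps G)=0$ for $j=0,1$. This property passes to subquotients \cite{V02}. If $G/H\cong\Zp$ and $M$ is finitely generated over $\Zp\ps H$, then $M$ is pseudo-null if and only if it is torsion over $\Zp\ps H$ (see \cite{V03} and \cite[Lemma 3.1]{HS}).

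If $G$ is uniform, the graded ring of $\F_p\ps G$ for the powers of the augmentation ideal is the symmetric algebra of $G/G^p$ \cite[Theorem 7.24]{DSMS}. The \emph{dimension} of a finitely generated $\F_p\ps G$-module is the Krull dimension of its graded module. It does not increase on passing to subquotients.

\begin{lemma}\label{modp}
Let $G$ be uniform of dimension $d$ and $M$ a finitely generated $\Zp\ps G$-module. If $M/p$ has dimension at most $d-2$, then $M$ is pseudo-null.
\end{lemma}

\begin{proof}
Write $\La=\Zp\ps G$ and $\Omega=\La/p$. Passing to graded modules gives $\Ext^j_\Omega(M/p,\Omega)=0$ for $j=0,1$. The $\Omega$-rank of $M[p]$ is at most that of $M/p$, so it is zero. By change of rings, $\Ext^j_\La(M,\Omega)=0$ for $j=0,1$. Hence $\Ext^j_\La(M,\La)/p=0$ for these $j$, and Nakayama's lemma applies.
\end{proof}

Now let $G=H\rtimes\Ga$, with $H=\Zp(1)$. For a character $\chi$, let $U_n(\chi)$ be the space $k[t]/t^{n+1}$, on which $a\in H$ acts by $\exp(at)$, and $\gamma\in\Ga$ acts by $t^j\mapsto\chi(\gamma)\gamma^jt^j$.

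\begin{lemma}\label{quotient}
Let $M$ be a compact $\Zp\ps G$-module which is finitely generated of positive rank over $\Zp\ps H$. Then there is a character $\chi$ such that $\Hom_G(M,U_n(\chi))\neq0$ for all $n\geq0$.
\end{lemma}

\begin{proof}
We may assume that $M$ is torsion-free over $\Zp\ps H$. Let $\tau$ be the generator $1$ of $H$, and put $Q_n=(M/(\tau-1)^{n+1}M)\ot k$. These spaces are finite-dimensional and nonzero. Choose a character $\chi$ occurring in $Q_0$. The operator $N=\log\tau$ on $Q_n$ satisfies $\gamma N\gamma^{-1}=\ep(\gamma)N$, and $N^n$ embeds $Q_0\ot\ep^n$ in $Q_n$. So there is a nonzero linear form $\varphi$ on $Q_n$ with $\varphi(\gamma x)=\chi\ep^n(\gamma)\varphi(x)$. The map $x\mapsto\sum_{j=0}^n\varphi(N^{n-j}x)t^j$ is a nonzero $G$-homomorphism.
\end{proof}

\subsection{Polynomials in many variables}

For a set $\omega$, let $R_\omega$ be the graded $k$-algebra of possibly infinite sums of bounded degree in commuting variables $x_i$ ($i\in\omega$), subject to $x_i^2=0$. For $\omega'\subset\omega$ there is a restriction homomorphism $R_\omega\to R_{\omega'}$, which sets the other variables to zero. An element is \emph{negligible} if its restriction to some cofinite subset vanishes. A homogeneous element of positive degree which is not negligible contains infinitely many pairwise disjoint monomials.

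\begin{lemma}\label{pouzet}
The negligible elements form a prime ideal of $R_\omega$.
\end{lemma}

\begin{proof}
They form a proper homogeneous ideal. Pouzet \cite{Po} proves that, in characteristic zero, if $f,g$ are nonzero homogeneous elements with $fg=0$, then some finite set of variables meets every monomial of $f$ and of $g$. If $fg$ is negligible, we apply this on a cofinite subset where $fg$ vanishes, and find that $f$ or $g$ is negligible.
\end{proof}

\begin{lemma}\label{LO}
For $d\geq1$ there is a function $\delta_d(b)$, tending to $0$ as $b\to\infty$, with the following property. Let $P\in k[x_1,\dots,x_N]$ have degree $d$, and contain $b$ pairwise disjoint squarefree monomials of degree $d$. Then $P$ has at most $\delta_d(b)2^N$ zeros in $\{0,1\}^N$.
\end{lemma}

\begin{proof}
Reducing modulo the $x_i^2-x_i$ does not change the $b$ given coefficients. Apply to all coefficients a $\Q$-linear map $k\to\Q$ which is nonzero on these $b$ elements. Substitute $x_i=(1+\xi_i)/2$ and clear denominators. The assertion is now the inequality of Razborov and Viola \cite{RV} (see \cite[Theorem 1.3]{MNV}), which allows $\delta_d(b)=O(b^{-1/(d2^{d+1})})$.
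\end{proof}

\section{Arithmetic preliminaries}\label{arith}

Until the end of Section \ref{proof}, $E$ satisfies the hypotheses of Theorem \ref{main}. Put $T=T_pE$, $V=T\ot\Qp$ and $K=\Q(\mu_{p^\infty})$. We identify $\Gal(K/\Q)$ with $\Ga$, so that $\ep$ is the cyclotomic character. Write $V(\chi)=V\ot\chi$. The Weil pairing gives $V(\chi)^*(1)=V(\chi^{-1})$. By Serre \cite{Se72}, the representation $\rho$ on $T$ has open image $G_E$ in $GL_2(\Zp)$.

Let $S_0$ consist of $p$, $\infty$ and the primes of bad reduction. The letters $S,\Sigma$ denote finite sets of places containing $S_0$, and $\Sigma^0=\Sigma\setminus\{p,\infty\}$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$, and $D_v$ the absolute Galois group of $\Q_v$. For each prime $\ell$, fix compatible $p$-power roots of $\ell$, and let $\kappa_\ell$ be the resulting Kummer cocycle with values in $\Zp(1)$. Put $\kappa_m=\sum_\ell\ord_\ell(m)\kappa_\ell$.

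\subsection{Fine Selmer groups}

Using continuous cochains, define
\[ C_\Sigma(M)=\Cone\big(C(G_\Sigma,M)\to C(D_p,M)\big)[-1],\]
and write $H^i_\Sigma(M)$ for its cohomology. Then $H^0_\Sigma(M)=0$, and $H^1_\Sigma(M)$ is the group of \emph{cocycles} on $G_\Sigma$ which vanish on $D_p$. In particular $H^1_\Sigma$ is left exact, and there is an exact sequence
\begin{equation}\label{les}
H^0(D_p,M)\lra H^1_\Sigma(M)\lra H^1(G_\Sigma,M)\lra H^1(D_p,M).
\end{equation}
Define $\widetilde H^i_\Sigma(M)$ in the same way, with $\bigoplus_{v\in\Sigma^0}C(D_v,M)$ in place of $C(D_p,M)$. For finite-dimensional $k$-representations, Poitou--Tate duality \cite[Chapters 5 and 6]{Nek} gives a functorial perfect pairing
\begin{equation}\label{PT}
H^i_\Sigma(M)\times\widetilde H^{3-i}_\Sigma(M^*(1))\lra k.
\end{equation}
Hence $H^i_\Sigma(V(\chi))=0$ for $i\neq1,2$. The local and global Euler characteristic formulas give
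\begin{equation}\label{euler}
\dim H^2_\Sigma(V(\chi))-\dim H^1_\Sigma(V(\chi))=1.
\end{equation}

Let $L\supset K$ be Galois over $\Q$ and unramified outside $\Sigma$, with group $G$. Suppose that $H=\Gal(L/K)$ is a pro-$p$ $p$-adic Lie group. Let $\cX_\Sigma(L)$ be the Pontryagin dual of $H^1_\Sigma(\Map(G,E[p^\infty]))$, where $\Map$ denotes continuous maps.

\begin{lemma}\label{X}
\begin{enumerate}
\item[(a)] $Y(E/L)$ is a subquotient of $\cX_\Sigma(L)$.
\item[(b)] For a finite-dimensional $k$-representation $U$ of $G$, we have $\Hom_G(\cX_\Sigma(L),U)=H^1_\Sigma(V\ot U)$. If $K\subset L'\subset L$ and $L'/\Q$ is Galois, then $\cX_\Sigma(L)_{\Gal(L/L')}=\cX_\Sigma(L')$.
\item[(c)] $\cX_\Sigma(L)$ is finitely generated over $\Zp\ps H$, and $H^1_\Sigma(V(\chi))=0$ for all but finitely many $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{les}) and Shapiro's lemma. For a finite $\Zp\ps G$-module $U$, left exactness gives
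\[ \Hom_G(\cX_\Sigma(L),U)=H^1_\Sigma\big(\Hom_G(U^\vee,\Map(G,E[p^\infty]))\big)=H^1_\Sigma(T\ot U),\]
and (b) follows by passing to limits. There are finitely many primes $w$ of $K$ above $\Sigma$. The groups $H^0(K_w,E[p^\infty])$ for $w\mid p$, and $H^1(K_w,E[p^\infty])$ for $w\nmid p$, are cofinitely generated over $\Zp$. So (\ref{les}) and Conjecture A show that $\cX_\Sigma(K)$ is finitely generated over $\Zp$. Now (c) follows from (b) and Nakayama's lemma.
\end{proof}

\subsection{Resonant primes}

A prime $\ell\notin S_0$ is \emph{resonant} for $\chi$ if $\chi(\ell)$ is an eigenvalue of the arithmetic Frobenius at $\ell$ on $V$. We then also say that $\chi$ is resonant for $\ell$. An equivalent condition is that Frobenius has the eigenvalue $1$ on $V(\chi)(-1)$, or on $V(\chi^{-1})$.

Let $M$ be a $k$-representation of $G_\Sigma$ and $\ell\notin\Sigma$. By the localization sequence, the cone of the inflation map $C_\Sigma(M)\to C_{\Sigma\cup\{\ell\}}(M)$ computes the cohomology of $M(-1)$ over $\F_\ell$, up to a shift. Thus
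\begin{equation}\label{infl}
H^*_\Sigma(M)=H^*_{\Sigma\cup\{\ell\}}(M)\quad\text{if $\mathrm{Frob}_\ell-1$ is invertible on $M(-1)$.}
\end{equation}
This applies when the composition factors of $M$ are twists $V(\chi)$ for which $\ell$ is not resonant.

We call $\ell\notin S_0$ ordinary or supersingular according to the reduction of $E$. By \cite[Th\'eor\`eme 20]{Se81}, there are $O(x/(\ln x)^{6/5})$ supersingular primes up to $x$. So they have density zero, and the sum of their reciprocals converges.

\begin{lemma}\label{six}
For each $\chi$, at most two ordinary primes are resonant for some $\chi\ep^j$ with $j\in\Z$. Each ordinary prime shares a resonant character with at most two other ordinary primes.
\end{lemma}

\begin{proof}
There is $s\in\overline\Q_p$ with $\log\chi(x)=s\log x$ for all $x\in\Ga$. If $\chi\ep^j(\ell)=\alpha$, then $\log\alpha=(s+j)\log\ell$. It therefore suffices to show, for each $s$, that there are no three ordinary primes $\ell_i$ with Frobenius eigenvalues $\alpha_i$ satisfying $\log\alpha_i\in(s+\Z)\log\ell_i$.

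Suppose that there are. For a sufficiently divisible integer $N$, put $y_i=N\log\ell_i$. The $y_i$ are linearly independent over $\Q$, and the six numbers $\exp(y_i)$, $\exp(sy_i)$ are defined and algebraic. The $p$-adic six exponentials theorem \cite{Se66} then says that $1$ and $s$ are linearly dependent over $\Q$. So a positive power of $\alpha_1$ is rational. This makes $\ell_1$ supersingular, a contradiction.
\end{proof}

\subsection{Cup products with Kummer classes}

Let $M$ be a finite-dimensional $k$-representation of $G_\Sigma$. Suppose that the open set $\mathcal U$ of $g\in G_\Sigma$ with $g-1$ invertible on $M$ is nonempty. Let $y\in H^1_\Sigma(M)$, and let $o$ be a linear form on $H^2_\Sigma(M(1))$. If $\ell\notin\Sigma$ has its Frobenius elements in $\mathcal U$, then $o(\kappa_\ell\cup y)$ is defined by (\ref{infl}). The next lemma shows that it really depends on $\ell$.

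\begin{lemma}\label{heis}
Let $N$ be a closed normal subgroup of $G_\Sigma$ acting trivially on $M$. Suppose that the $k$-span of $y(N)$ contains an irreducible subrepresentation $W'$ such that
\begin{enumerate}
\item[(i)] $o$ does not vanish on the image of $H^2_\Sigma(W'(1))$;
\item[(ii)] $H^1(G_\Sigma/N,W'^*)=0$, and $H^0(D_v,W'^*)=0$ for $v\in\Sigma^0$;
\item[(iii)] $W'^*$ is not a composition factor of $M$.
\end{enumerate}
Then there are nonempty open sets $U,U'\subset\mathcal U$ such that $o(\kappa_\ell\cup y)\neq o(\kappa_{\ell'}\cup y)$ whenever $\ell,\ell'\notin\Sigma$ have Frobenius elements in $U,U'$ respectively.
\end{lemma}

\begin{proof}
By (\ref{PT}), $o$ is represented by a cocycle $u$ with values in $M^*$, together with elements $u_v\in M^*$ such that $u|_{D_v}=du_v$ for $v\in\Sigma^0$. Over $\Sigma\cup\{\ell\}$ it is represented by the same data and $u_\ell=(g-1)^{-1}u(g)$, where $g\in D_\ell$ is a Frobenius element.

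We have $H^2(G_\Sigma,k)=0$, by the Euler characteristic formula and $\dim H^1(G_\Sigma,k)=1$. So $y\cup u=dc$ for a continuous $1$-cochain $c$. The cochains $c_p=c|_{D_p}$ and $c_v=c|_{D_v}+y\cup u_v$ for $v\in\Sigma^0\cup\{\ell\}$ are homomorphisms to $k$. Since $\kappa_\ell\cup y\cup u=-d(\kappa_\ell\cup c)$, the definition of the pairing (\ref{PT}) gives, up to a universal sign,
\[ o(\kappa_\ell\cup y)=\sum_{v\in\Sigma^0\cup\{p,\ell\}}\inv_v(\kappa_\ell\cup c_v).\]
For $v\neq p$ the homomorphism $c_v$ is unramified. So the terms with $v\in\Sigma^0$ vanish, and the term at $\ell$ is $\pm c_\ell(g)$. The term at $p$ is a constant multiple of $\log\ell$. Thus $o(\kappa_\ell\cup y)=\Psi(g)$ for the continuous function
\[ \Psi(g)=\pm\big(c(g)+\langle y(g),g(g-1)^{-1}u(g)\rangle\big)+c_0\log\ep(g)\qquad(g\in\mathcal U),\]
where the sign and $c_0\in k$ are independent of $\ell$. It is enough to show that $\Psi$ is not constant. From $c(gh)=c(g)+c(h)-\langle y(g),gu(h)\rangle$ we obtain, for $a,b\in N$,
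\begin{equation}\label{comm}
\Psi(gab)-\Psi(gba)=\pm\big(\langle y(a),u(b)\rangle-\langle y(b),u(a)\rangle\big).
\end{equation}

Let $J\subset M\oplus M^*$ be the span of the $(y(a),u(a))$ for $a\in N$. It is a subrepresentation, and its projection $J_1\subset M$ contains $W'$. By (i) and duality, the class of $(u,(u_v))$ has nonzero image in $\widetilde H^1_\Sigma(W'^*)$. By (ii), this group embeds in $H^1(G_\Sigma,W'^*)$, which embeds in $\Hom(N,W'^*)$. Hence $J\to M^*\to W'^*$ is surjective. If (\ref{comm}) vanished for all $a,b$, then $J\cap M^*$ would annihilate $J_1$, and this surjection would factor through $J_1$. That contradicts (iii).
\end{proof}

\section{Classes ramified at a resonant prime}\label{deficient}

Put $\La=\Zp\ps\Ga$ and $\TT=T\ot\La$, with $g$ acting by $\rho(g)\ot[\ep(g)]^{-1}$. Each character $\chi$ induces a map $\TT\to V(\chi^{-1})$. The ring $\La$ is a product of $p-1$ power series rings. By the Euler characteristic formula, $H^1(G_{S_0},\TT)$ has positive rank over each factor. Fix a cocycle $z$ whose class is non-torsion over each factor, and let $z_\chi$ be its specialization. Call $\ell\notin S_0$ \emph{deficient} if $z_\chi$ is zero in $H^1(D_\ell,V(\chi^{-1}))$ for some $\chi$ resonant for $\ell$.

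\begin{lemma}\label{oneprime}
Suppose that $H^1_S(V(\chi))=0$, and that $H^1(D_v,V(\chi))=0$ for all $v\in S^0$. Let $\Sigma\supset S$. If $\Sigma\setminus S$ contains no deficient prime, and at most one prime resonant for $\chi$, then $H^1_\Sigma(V(\chi))=0$.
\end{lemma}

\begin{proof}
By (\ref{infl}) we may assume that $\Sigma=S\cup\{\ell\}$ with $\ell$ resonant. Let $y\in H^1_\Sigma(V(\chi))$. The local invariants of $y\cup z_\chi$ vanish on $S$, hence also at $\ell$. The two Frobenius eigenvalues at $\ell$ are distinct, so the unramified part of $H^1(D_\ell,V(\chi^{-1}))$ is a line. It is spanned by $z_\chi$. By local duality $y$ is unramified at $\ell$, and so $y\in H^1_S(V(\chi))=0$.
\end{proof}

\begin{proposition}\label{rare}
The sum of $1/\ell$ over the deficient primes converges.
\end{proposition}

\begin{proof}
Write $\cG=G_{S_0}$ and $N=\ker\rho\subset\cG$. Below, $c_1,c_2,\dots$ are positive constants depending only on $E$, $p$ and $z$, and $n$ is a large integer. Say that $\chi$ is resonant for $g\in\cG$ if $\chi(\ep(g))$ is an eigenvalue of $\rho(g)$. Let $\mathcal B$ be the set of $g$ such that $z_\chi(g)\in(g-1)V(\chi^{-1})$ for some such $\chi$. It is stable under conjugation, and contains the Frobenius elements of the deficient primes.

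\emph{Step 1: the image of $z$.} The group $N$ acts trivially on $\TT$, so $J=z(N)$ is a closed $\cG$-stable subgroup. Choose a scalar $u\neq1$ in $G_E\cap(1+p\Zp)$. It acts on $\TT$ by $\theta=u[u^2]^{-1}\in\La$. The ring $\La$ is finite over $\Zp\ps{\theta-1}$, so $J$ is a finitely generated module over the latter ring. Let $\mathfrak m=(p,\theta-1)$ be its maximal ideal. Since $u$ is central, $\theta-1$ annihilates $H^1(G_E,\TT)$. Thus $J$ has nonzero projection to every factor of $\TT$. As $V$ is absolutely irreducible, there is a non-zero-divisor $f\in\La$ with $f\TT\subset\La J$.

\emph{Step 2: finite levels.} Let $\mathfrak b_n$ be the kernel of $\La\to(\Z/p^n)[(\Z/p^n)^\times]$, and put
\[ J_n=\mathfrak m^nJ+\mathfrak b_n\TT,\qquad \cG_n=\{g:\rho(g)\equiv1\bmod p^n,\ z(g)\in J_n\}.\]
Then $\cG_n$ is the kernel of the homomorphism $(z,\rho)$ to $(\TT/J_n)\rtimes(G_E\bmod p^n)$. The image of $N$ has order at most $|J/\mathfrak m^nJ|=p^{O(n^2)}$. The kernel of $G_E\to GL_2(\Z/p^n)$ has four generators, and $\TT/J_n$ is killed by $p^n$, so this kernel contributes a further factor of at most $p^{4n}$. Hence $[\cG:\cG_n]\leq p^{c_1n^2}$. We shall prove that
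\begin{equation}\label{measure}
\operatorname{vol}(\mathcal B\cG_n)=O(p^{-c_2n})
\end{equation}
for the Haar probability measure.

\emph{Step 3: discarding a small set.} Put $\nu=\lfloor n/20\rfloor$. Call $g$ \emph{generic} if
\[ |\rho_{21}(g)|\geq p^{-\nu},\qquad|\log\ep(g)|\geq p^{-\nu},\qquad|\chi(f)|\geq p^{-\nu}\ \text{for all $\chi$ resonant for $g$}.\]
This depends only on $\rho(g)$. The first two conditions fail with probability $O(p^{-\nu})$. If the third fails, Weierstrass preparation shows that $\chi$ is uniformly within $O(p^{-c_3\nu})$ of one of the finitely many zeros $\chi_0$ of $f$. Writing $e=\ep(g)=\det\rho(g)$, the trace of $\rho(g)$ is then within $O(p^{-c_3\nu})$ of $\chi_0(e)+e/\chi_0(e)$, which is a Lipschitz function of $e$. There are at most $(j+1)p^{2j}$ matrices modulo $p^j$ with a given trace and determinant. So the non-generic elements have measure $O(p^{-c_4n})$.

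Let $g$ be generic and $e=\ep(g)$. The closed subgroup generated by $e^{p-1}$ contains $1+p^\nu\Zp$. So at most $2p^\nu$ characters are resonant for $g$. For such a $\chi$, the number $\chi(e)^{p-1}$ is a principal unit in a field of degree at most two over $\Qp$. Since $p$ is odd, it follows that
\begin{equation}\label{bn}
|\chi(x)|\leq p^{\nu-n}\qquad(x\in\mathfrak b_n).
\end{equation}
This estimate uses only the second condition for genericity. The row vector $\lambda=(\rho_{21}(g),\chi(e)-\rho_{11}(g))$ satisfies $\lambda\rho(g)=\chi(e)\lambda$. Thus the map $\varphi_{g,\chi}=\lambda\ot\chi:\TT\to\overline\Q_p$ is $g$-invariant.

\emph{Step 4: proof of (\ref{measure}).} Suppose that $g$ is generic and that $g'\in g\cG_n$ lies in $\mathcal B$, with character $\chi'$. Then $\varphi_{g',\chi'}(z(g'))=0$. As $\rho(g)\equiv\rho(g')\bmod p^n$, some eigenvalue $\alpha$ of $\rho(g)$ is within $p^{-n/2}$ of $\chi'(\ep(g'))$. By (\ref{bn}) for $g'$, the number $\beta=\alpha/\chi'(e)$ satisfies $|\beta-1|\leq p^{-n/2}$. Define
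\[ \chi(x)=\chi'(x)\exp(\log\beta\cdot\log x/\log e).\]
Then $\chi(e)=\alpha$, and $\varphi=\varphi_{g,\chi}$ is uniformly within $p^{\nu-n/2}$ of $\varphi_{g',\chi'}$.

Put $h=\max_{x\in J}|\varphi(x)|$ and $q=\max(|p|,|\chi(\theta-1)|)$, so that $1/p\leq q<1$. Step 1 gives $h\geq|\chi(f)\rho_{21}(g)|\geq p^{-2\nu}$. Since $z(g')-z(g)\in J_n$, we get from (\ref{bn})
\begin{equation}\label{small}
|\varphi(z(g))|\leq\max(hq^n,p^{\nu-n/2})\leq hq^{7\nu}.
\end{equation}
Now fix $\rho(g)$. Then $z(g)$ is uniformly distributed on a coset of $J$. Multiplying by powers of $p$ or of $\theta-1$, we see that $|\varphi|$ takes each value $hq^i$ ($i\geq0$) on $J$. So the subgroup of $J$ where $|\varphi|\leq hq^{7\nu}$ has index at least $p^{7\nu}$. For each $\chi$, the inequality (\ref{small}) therefore has probability at most $p^{-7\nu}$. Summing over the at most $2p^\nu$ resonant characters proves (\ref{measure}).

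\emph{Step 5: counting primes.} Let $\Delta_n$ be the absolute discriminant of the field cut out by $\cG_n$. As this field is Galois and unramified outside $S_0$, we have $\ln\Delta_n\leq p^{c_5n^2}$ by \cite[Proposition 6]{Se81}. By \cite[Theorem 1.4]{LMO}, the number of primes up to $x$ with Frobenius in a conjugation-stable subset of $\cG/\cG_n$ of density $\delta$ is $O(\delta x/\ln x)$, provided $\ln x\geq c_6(\ln\Delta_n)^2$. We may take $n=\lfloor c_7\sqrt{\ln\ln x}\rfloor$. The number of deficient primes up to $x$ is then
\[ O\Big(\frac{x}{\ln x}\exp\big(-c_8\sqrt{\ln\ln x}\big)\Big).\]
The proposition follows by partial summation, since $\int^\infty\exp(-c_8\sqrt w)\,dw$ converges.
\end{proof}

\section{Deformation along a Kummer class}\label{deform}

In this section we fix $\chi$ and $S$, and put $W=V(\chi)$. Let $\cP$ be the set of ordinary primes outside $S$ which are resonant for no $\chi\ep^j$. By Lemma \ref{six}, it has density one among the primes. All sets $\Sigma$ will satisfy $S\subset\Sigma\subset S\cup\cP$.

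Let $\mathcal K$ be the $k$-span of the cocycles $\kappa_\ell$ for primes $\ell\in S\cup\cP$. For a finite-dimensional commutative $k$-algebra $A$ and $\kappa\in\mathcal K\ot A$, put
\[ M_n(\kappa)=W\ot A[t]/t^{n+1}=\bigoplus_{j=0}^nW(j)\ot A,\]
where $g$ acts by the natural action on the right hand side, followed by multiplication by $\exp(\kappa(g)t)$. By (\ref{infl}), the groups $H^*_\Sigma(M_n(\kappa))$ do not depend on $\Sigma$, as long as $\kappa$ is unramified outside $\Sigma$.

\begin{proposition}\label{generic}
There is an $n$ with the following property. The positive integers $m$ whose prime factors all lie in $S\cup\cP$, and for which $H^1_\Sigma(M_n(\kappa_m))\neq0$, have natural density zero.
\end{proposition}

The proof needs three lemmas. Write $H^d_j=H^d_S(W(j))$. By Lemma \ref{X}(c), $s=\sum_{j\geq0}\dim H^1_j$ is finite. We may assume that $s>0$, since otherwise $n=0$ will do.

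\subsection{The obstruction matrix}

\begin{lemma}\label{matrix}
There are $A$-linear maps
\[ O_n(\kappa):\bigoplus_{j=0}^nH^1_j\ot A\lra\bigoplus_{j=0}^nH^2_j\ot A\]
with kernel $H^1_\Sigma(M_n(\kappa))$ and cokernel $H^2_\Sigma(M_n(\kappa))$. These identifications are compatible with change of $A$ and with the filtration by powers of $t$. The block from $H^1_a$ to $H^2_j$ is zero for $j\leq a$. For $j>a$ it is a homogeneous polynomial function on $\mathcal K$ of degree $j-a$, independent of $n$ and $A$.
\end{lemma}

\begin{proof}
Let $C_j=\varinjlim_\Sigma C_\Sigma(W(j))$. Its cohomology is $H^*_j$, which lies in degrees $1$ and $2$. Choose a $k$-linear contraction of $C_j$ onto its cohomology, that is, chain maps $\iota,\pi$ and a homotopy $h$ with $\pi\iota=1$ and $\iota\pi-1=dh+hd$. The complex $\varinjlim_\Sigma C_\Sigma(M_n(\kappa))$ is $\bigoplus_{j\leq n}C_j\ot A$ with differential $d+\sum_{b\geq1}\partial_b$. Here $\partial_b$ comes from the term $(\kappa t)^b/b!$ in the Galois action, so it raises $j$ by $b$ and is homogeneous of degree $b$ in $\kappa$. Put $\partial=\sum_b\partial_b$. The operator $h\partial$ is nilpotent. By the homological perturbation lemma \cite{Cr}, our complex is quasi-isomorphic to the two-term complex with differential
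\[ O_n(\kappa)=\pi\partial(1-h\partial)^{-1}\iota,\]
through the maps $(1-h\partial)^{-1}\iota$ and $\pi(1-\partial h)^{-1}$. All the assertions can be read off from these formulas.
\end{proof}

Fix bases of the $H^d_j$. For large $n$, the matrix $O_n$ has $s$ columns, and each $s\times s$ minor is either zero or a homogeneous polynomial of positive degree in $\kappa$.

\subsection{Pairs of primes}

\begin{lemma}\label{pairs}
There are distinct primes $\ell_1,\ell_1',\ell_2,\ell_2',\dots$ in $\cP$ such that, with $w_i=\max\big(\ln(\ell_i'/\ell_i),\ln(\ell_i/\ell_i')\big)$, the following hold.
\begin{enumerate}
\item[(a)] We have $w_i\leq1$ and $\sum_iw_i/\ell_i<\infty$.
\item[(b)] For every finite Galois extension of $\Q$, and all conjugacy classes $C,C'$ of its group, $\sum1/\ell_i$ diverges over those $i$ for which $\ell_i,\ell_i'$ have Frobenius classes $C,C'$ respectively.
\end{enumerate}
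\end{lemma}

\begin{proof}
List the countably many conditions in (b), repeating each infinitely often. At stage $b$, choose finitely many pairs of unused primes which satisfy the $b$-th condition, with $w_i\leq2^{-b}$ and $1\leq\sum1/\ell_i\leq2$. This is possible by the Chebotarev theorem. Indeed, for large $x$ the interval $(x,x\exp(2^{-b})]$ contains $\gg x/\ln x$ primes of $\cP$ in each class, and the sum of $1/\ln x$ over consecutive such intervals diverges.
\end{proof}

Fix such pairs and put $\eta_i=\kappa_{\ell_i'}-\kappa_{\ell_i}$. Call a set $\omega$ of indices \emph{rich} if it contains infinitely many $i$ satisfying each condition in (b). Put $\eta_\omega=\sum_{i\in\omega}x_i\eta_i$. Substitution gives a matrix $O_n(\eta_\omega)$ over $R_\omega$, compatible with restriction to finite subsets of $\omega$.

\begin{lemma}\label{fullrank}
There is an $n_1$ such that, for every rich $\omega$, some $s\times s$ minor of $O_{n_1}(\eta_\omega)$ is not negligible.
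\end{lemma}

\begin{proof}
Choose $n_0$ so that for all $n\geq n_0$:
\begin{enumerate}
\item[(1)] $H^1_j=0$ for $j\geq n-1$;
\item[(2)] $H^0(D_v,W(n-1)^*)=0$ for $v\in S^0$;
\item[(3)] $W(n-1)^*$ is not isomorphic to any $W(j)$ with $j\geq0$.
\end{enumerate}
For (2), consider the Frobenius eigenvalues on the inertia invariants; for (3), compare determinants. Note that (2) also holds for $v\in\cP$, by non-resonance. We take $n_1=n_0+s$.

By Lemma \ref{pouzet}, the quotient of $R_\omega$ by the negligible elements has a field of fractions, and we compute ranks over this field. For $n\geq n_0$ we have $\dim H^2_n=1$ by (\ref{euler}), so $O_n$ is obtained from $O_{n-1}$ by adding one row. There is therefore an $n$ with $n_0\leq n\leq n_1$ for which this row does not increase the rank. It suffices to show that $O_n=O_n(\eta_\omega)$ has rank $s$.

Suppose not. Clearing denominators, and removing finitely many elements from $\omega$, we find a nonzero column vector $y$ and a row vector $w$ over $R_\omega$ with
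\[ O_ny=0,\qquad wO_n=0,\]
such that the last entry $Q$ of $w$ is not negligible, and each entry of $y$ is either zero or not negligible. For a finite set $\Xi\subset\omega$, put $\cM=M_n(\eta_\Xi)$, with coefficient algebra $R_\Xi$, and $\Sigma=S\cup\{\ell_i,\ell_i':i\in\Xi\}$. Then $y$ defines a cocycle $y_\Xi\in H^1_\Sigma(\cM)$.

\emph{Step 1: the leading term.} We claim that there are $j\leq n-1$ and a non-negligible $P\in R_\omega$ with the following property. For every $\Xi$, the cocycle $y_\Xi$ is cohomologous to a cocycle $y'$ with values in $t^j\cM$, and $P|_\Xi$ is obtained from the class of $y'$ in $H^1(G_\Sigma,W(j))\ot R_\Xi$ by applying a linear form to the first factor.

Let $y_a\in H^1_a\ot R_\omega$ be the first nonzero component of $y$. Then $a\leq n-2$. The cocycle $y_\Xi$ has values in $t^a\cM$ and leading term $y_a|_\Xi$. If $y_a$ has non-negligible image in $H^1(G_S,W(a))\ot R_\omega$, the claim holds with $j=a$.

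Otherwise $H^0(D_p,W(a))\neq0$ by (\ref{les}). By Imai's theorem \cite{Im}, an elliptic curve with potentially good reduction has finite torsion over $\Qp(\mu_{p^\infty})$. So $E$ has potentially multiplicative reduction at $p$. The $D_p$-invariants of $W(a)$ thus form a line $k\xi$, and as a $D_p$-module $W(a+1)$ is the extension of $k$ by $k(1)$ given by the Tate parameter $q_E$. After removing finitely many more indices, we have $y_a=d\xi\ot P_0$ with $P_0$ non-negligible. The cocycle $y'=y_\Xi-d(\xi\ot P_0)$ has values in $t^{a+1}\cM$. Since $y_\Xi$ vanishes on $D_p$, the leading term of $y'$ on $D_p$ is $-\sum_i(\eta_i\cup\xi)\ot x_iP_0$. The kernel of $H^1(D_p,k(1))\to H^1(D_p,W(a+1))$ is spanned by $q_E$, which has nonzero valuation. This map is therefore injective on the line spanned by the units. On that line $\eta_i$ has coordinate $\log(\ell_i'/\ell_i)\neq0$. So the claim holds with $j=a+1$ and $P=P_0\sum_i\log(\ell_i'/\ell_i)x_i$, which is non-negligible by Lemma \ref{pouzet}.

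\emph{Step 2: the image of the cocycle.} Put $\lambda=\sum_{i\in\omega}x_i$ and $P'=\lambda^{n-1-j}P$. By Lemma \ref{pouzet}, $QP'\neq0$. Fix $\Xi$ so that $QP'$ is nonzero in $R_\Xi$, and a $k$-linear form $c$ on $R_\Xi$ with $c(QP')\neq0$.

Let $N\subset G_\Sigma$ be the subgroup fixing $E[p^\infty]$ and all $p$-power roots of the $\ell_i'/\ell_i$, for $i\in\Xi$. It acts trivially on $\cM$. For every character $\chi'$ we have
\begin{equation}\label{van}
H^1(G_\Sigma/N,V(\chi'))=0.
\end{equation}
Indeed, $G_\Sigma/N$ is an extension of $G_E$ by a subgroup of $\Zp(1)^\Xi$, and this subgroup has no nonzero equivariant map to $V(\chi')$. Moreover $G_E\cap SL_2(\Zp)$ has no $H^0$ or $H^1$ on $V$, by Lazard's comparison with the cohomology of $\mathfrak{sl}_2$ \cite{Laz}.

By (\ref{van}), linearly independent classes in $H^1(G_\Sigma,W(j))$ remain independent on $N$. Since $W(j)$ is absolutely irreducible, Step 1 shows that the span of $y_\Xi(N)=y'(N)$ is a subrepresentation of $t^j\cM$ whose image in $W(j)\ot R_\Xi$ contains $W(j)\ot P$. A product of suitable inertia elements at the $\ell_i'$ gives $\tau\in G_\Sigma$ acting trivially on $T$, with $\eta_i(\tau)=1$ for all $i\in\Xi$. It acts on $\cM$ by $\exp(\lambda t)$. Put $M=\cM/t^n\cM$, and let $\bar y\in H^1_\Sigma(M)$ be the image of $y_\Xi$. Applying $(\tau-1)^{n-1-j}$, we see that the span of $\bar y(N)$ contains
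\[ W'=W(n-1)\ot P'\cong W(n-1).\]

\emph{Step 3: one more pair of primes.} Multiplication by $t$ embeds $M(1)$ in $\cM$. The row vector $w$ defines an $R_\Xi$-linear map on $H^2_\Sigma(\cM)$, the cokernel of $O_n(\eta_\Xi)$. Let $o$ be the composite
\[ H^2_\Sigma(M(1))\stackrel{t}{\lra}H^2_\Sigma(\cM)\stackrel{w}{\lra}R_\Xi\stackrel{c}{\lra}k.\]
On $H^2_\Sigma(W'(1))=H^2_n$ it is multiplication by $c(QP')\neq0$. Together with (2), (3) and (\ref{van}), this verifies the hypotheses of Lemma \ref{heis}; the set $\mathcal U$ contains the Frobenius elements of $\cP\setminus\Sigma$. Since $\omega$ is rich, there is $i\in\omega\setminus\Xi$ with $o(\eta_i\cup\bar y)\neq0$.

On the other hand, consider the exact sequence
\[ 0\lra\cM x_i\lra M_n(\eta_{\Xi\cup\{i\}})\lra\cM\lra0.\]
Its connecting map sends $y_\Xi$ to $\pm t(\eta_i\cup\bar y)$. But $y_\Xi$ lifts to $y_{\Xi\cup\{i\}}$, so this class is zero. Hence $o(\eta_i\cup\bar y)=0$, a contradiction.
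\end{proof}

\subsection{Proof of Proposition \ref{generic}}

Take $n=n_1$. If some $s\times s$ minor of $O_n(\kappa_m)$ is nonzero, then $H^1_\Sigma(M_n(\kappa_m))=0$. Let $\delta(b)$ be the maximum of the functions $\delta_d(b)$ of Lemma \ref{LO}, over the degrees $d$ of the nonzero minors.

For a positive integer $N$, put
\[ I_N(m)=\{i\leq N:\ord_{\ell_i}(m)+\ord_{\ell_i'}(m)=1\}.\]
Let $\omega$ be a random set which contains the indices $i$ independently, with probabilities
\[ (1/\ell_i+1/\ell_i')(1-1/\ell_i)(1-1/\ell_i')\asymp1/\ell_i.\]
For $m$ uniform in $[1,X]$, the distribution of $I_N(m)$ tends to that of $\omega\cap[1,N]$ as $X\to\infty$. By Lemma \ref{pairs} and the Borel--Cantelli lemma, almost surely $\omega$ is rich and $\sum_{i\in\omega}w_i<\infty$. By Lemma \ref{fullrank}, almost surely some minor of $O_n(\eta_\omega)$ contains infinitely many pairwise disjoint monomials.

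Let $\epsilon>0$. Choose $B$ so that $\sum_{i\in\omega}w_i\leq B$ with probability greater than $1-\epsilon$. Then choose $b$ with $\exp(B)\delta(b)<\epsilon$. Call a finite set $I$ of indices \emph{good} if $\sum_{i\in I}w_i\leq B$ and some minor of $O_n(\eta_I)$ contains $b$ pairwise disjoint monomials. For $N$ large and fixed, $I_N(m)$ is good outside a set of $m$ of density less than $2\epsilon$.

Partition the positive integers into classes by allowing the exchange of $\ell_i$ and $\ell_i'$ for $i\in I_N(m)$. The set $I=I_N(m)$ is constant on a class, and so is the property of being composed of primes in $S\cup\cP$. A class consists of the integers
\[ m_0\prod_{i\in I}(\ell_i'/\ell_i)^{x_i},\qquad x\in\{0,1\}^I,\]
whose Kummer cocycles are $\kappa_{m_0}+\sum_ix_i\eta_i$. A minor of degree $d$, evaluated on these cocycles, is a polynomial in $x$ of degree at most $d$. By homogeneity, its squarefree terms of degree $d$ are those of the same minor of $O_n(\eta_I)$. If $I$ is good, Lemma \ref{LO} shows that all minors vanish on a proportion at most $\delta(b)$ of the class. A class with good $I$ which meets $[1,X]$ is contained in $[1,\exp(B)X]$. So the number of exceptional $m\leq X$ is at most
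\[ \exp(B)\delta(b)X+2\epsilon X+o(X)\leq3\epsilon X+o(X).\]
As $\epsilon$ is arbitrary, the proposition follows. \qed

\section{Pseudo-nullity in multi-false-Tate extensions}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\epsilon>0$. For $B$ larger than all the primes in $S_0$, let $\mathcal N_B$ consist of
\begin{itemize}
\item the supersingular primes and the deficient primes greater than $B$;
\item the products $\ell\ell'$ of two distinct ordinary primes greater than $B$ which share a resonant character.
\end{itemize}
By Lemma \ref{six}, the reciprocals of the products have sum at most $2\sum_{\ell>B}\ell^{-2}$. By Proposition \ref{rare} and Serre's bound for supersingular primes, we can therefore choose $B$ with $\sum_{a\in\mathcal N_B}1/a<\epsilon$. We discard the tuples for which $m_1\cdots m_r$ is divisible by an element of $\mathcal N_B$. They have upper density at most $r^2\epsilon$. We also discard those for which $m_1$ is a $p$-th power.

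Let $S$ consist of $\infty$ and the primes up to $B$. For a remaining tuple, let $\Sigma$ be the union of $S$ and the prime factors of $m_1\cdots m_r$. Let $\mathcal E$ be the set of $\chi$ such that $H^1_S(V(\chi))\neq0$, or $H^1(D_v,V(\chi))\neq0$ for some $v\in S^0$. It does not depend on the tuple, and it is finite. Indeed, the first condition is covered by Lemma \ref{X}(c). The second leaves finitely many possibilities for $\chi(v)$, and $v$ generates an open subgroup of $\Ga$.

For $\chi\notin\mathcal E$, Lemma \ref{oneprime} gives $H^1_\Sigma(V(\chi))=0$. For $\chi\in\mathcal E$, let $S_\chi$ be the union of $S$ and the at most two ordinary primes resonant for some $\chi\ep^j$. Apply Proposition \ref{generic} to $\chi$ and $S_\chi$. With the corresponding set $\cP$, we have $\Sigma\subset S_\chi\cup\cP$. So there is an $n$ such that, after discarding a set of $m_1$ of density zero,
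\[ H^1_\Sigma(M_n(\kappa_{m_1}))\subset H^1_{\Sigma\cup S_\chi}(M_n(\kappa_{m_1}))=0.\]
We do this for each of the finitely many $\chi\in\mathcal E$.

Put $L_1=K(m_1^{1/p^\infty})$. The map $(\kappa_{m_1},\ep)$ identifies $\Gal(L_1/\Q)$ with $\Zp(1)\rtimes\Ga$, and then $V\ot U_n(\chi)=M_n(\kappa_{m_1})$. By Lemma \ref{X}(b), we have shown that for every $\chi$ there is an $n$ with $\Hom_{\Gal(L_1/\Q)}(\cX_\Sigma(L_1),U_n(\chi))=0$. By Lemma \ref{quotient}, $\cX_\Sigma(L_1)$ is torsion over $\Zp\ps{\Gal(L_1/K)}$.

The group $H=\Gal(L/K)$ is a free $\Zp$-module, and $\cX_\Sigma(L)$ is finitely generated over $\Zp\ps H$, with $\Gal(L/L_1)$-coinvariants $\cX_\Sigma(L_1)$. Its Fitting ideal thus has nonzero image in $\Zp\ps{\Gal(L_1/K)}$, so it is torsion over $\Zp\ps H$. By Lemma \ref{X}(a), the same is true of $Y(E/L)$, which is therefore pseudo-null. The discarded tuples have upper density at most $r^2\epsilon$, and $\epsilon$ is arbitrary.
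\end{proof}

\section{The curves of conductor 11}\label{examples}

In this section $p=5$, $E=X_0(11)$, $F=\Q(\mu_5)$ and $G=\Gal(F_\infty/F)$. We use the following facts; see \cite{Cre}. The curve $E$ has split multiplicative reduction at $11$, with minimal discriminant $-11^5$. We have $E[5]\cong\mu_5\oplus\Z/5$, and the quotients of $E$ by these two subgroups have minimal discriminant $-11$. They are the other two curves of conductor $11$.

The prime $11$ splits completely in $F$. For $v\mid11$, let $\mathcal L_v\subset E[5]$ be the subgroup $\mu_5$ of the Tate curve over $F_v$.

\begin{lemma}\label{lines}
The four lines $\mathcal L_v$ are distinct, and $G=1+5M_2(\Z_5)$.
\end{lemma}

\begin{proof}
The Tate parameter of $E/\mathcal L_v$ has valuation $25$. So $\mathcal L_v$ is neither of the two rational lines. The group $\Gal(F/\Q)$ permutes the other four lines transitively, which proves the first assertion. The Tate parameter of $E$ has valuation $5$. So inertia at $v$ contains an element $1+5N_v$ such that $N_v\bmod5$ is nilpotent with image $\mathcal L_v$. These matrices span $\mathfrak{sl}_2(\F_5)$, and $\det G=1+5\Z_5$. Thus $G$ surjects onto the Frattini quotient of $1+5M_2(\Z_5)$.
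\end{proof}

In particular, $G$ is uniform and $G/G^5=M_2(\F_5)$. Let $\cG$ be the Galois group of the maximal extension of $F$ unramified outside $55$, and $D$ a decomposition group at the prime above $5$. For a $\cG$-module $M$, let $Z(M)$ be the group of cocycles which vanish on $D$.

\begin{lemma}\label{cyclic}
We have $\dim Z(\F_5)\leq1$. A nonzero element of $Z(\F_5)$ is ramified at every $v\mid11$.
\end{lemma}

\begin{proof}
The field $F$ has class number one. By class field theory, $Z(\F_5)$ is dual to the quotient of $\bigoplus_{v\mid11}\F_v^\times/\F_v^{\times5}\cong\F_5^4$ by the image of the $5$-units. Here $\F_v$ is the residue field. The elements $\zeta_5$, $(1+\sqrt5)/2$ and $5$ lie in three different eigenspaces of $F^\times/F^{\times5}$ for $\Gal(F/\Q)$. Modulo $v$, the first has order $5$ and the second is $4$ or $8$. The fifth powers in $\F_{11}^\times$ are $\pm1$, so all three have nonzero image. These images are therefore independent. A nonzero element of $Z(\F_5)$ is ramified at some $v$, and hence at all of them, because it spans a line stable under $\Gal(F/\Q)$.
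\end{proof}

\begin{proof}[Proof of Theorem \ref{eleven}]
Let $\Omega=\F_5\ps G$, with augmentation ideal $I$, and $\cX=Z(\Map(G,\F_5))^\vee$. As in Lemma \ref{X}, the module $X'(F_\infty)/5$ is a subquotient of $\cX$, and $\Hom_G(\cX,U)=Z(U)$ for finite $\Omega$-modules $U$. We show that $\cX$ has dimension at most two.

By Lemma \ref{cyclic} and Nakayama's lemma, we may assume that $\cX=\Omega/\mathfrak a$ for a left ideal $\mathfrak a\subset I$. The augmentation corresponds to a generator $y$ of $Z(\F_5)$. Let $\mathfrak a_1$ be the image of $\mathfrak a$ in $I/I^2=G/G^5$. For $v\mid11$, since $y$ is ramified at $v$, there is a Frobenius lift $\phi_v$ with $y(\phi_v)=0$.

Let $\psi:G\to\F_5$ be a nonzero homomorphism which annihilates $\mathfrak a_1$. Then $\cX$ maps onto the extension of $\F_5$ by $\F_5$ with class $\psi$. So $y$ lifts to a cocycle with values in that extension, and $\psi\cup y=0$. The cup product on the plane $H^1(F_v,\F_5)$ is alternating and nondegenerate. Hence $\psi$ is a multiple of $y$ locally at $v$, and $\psi(\phi_v)=0$. This proves that $\mathfrak a_1$ contains the image $\Phi_v\in M_2(\F_5)$ of each $\phi_v$.

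On the Tate module, $\phi_v$ acts by $11$ on the submodule $\Z_5(1)$ and trivially on the quotient. So $\Phi_v=(\phi_v-1)/5\bmod5$ has rank one, with image $\mathcal L_v$. By Lemma \ref{lines}, $\dim\mathfrak a_1\geq2$. Thus $\gr\cX$ is a quotient of a polynomial ring in two variables, as required.

It follows that $X'(F_\infty)/5$ has dimension at most two, and $X'(F_\infty)$ is pseudo-null by Lemma \ref{modp}. For a curve $E'$ of conductor $11$, the fine Selmer group over $F_\infty$ is $\Hom(X'(F_\infty),E'[5^\infty])$. So $Y(E'/F_\infty)/5$ is an extension of $X'(F_\infty)/5$ by itself, and Lemma \ref{modp} applies again.

Finally, put $G_n=G^{5^n}=\Gal(F_\infty/F_n)$. By \cite[proof of Lemma 3.10]{Lim}, the inverse limit of the $\WK_{2i}(F_n)$ is $X'(F_\infty)(i)$. By \cite[Proposition 4.5]{Lim}, the cokernel of the codescent map
\[ X'(F_\infty)(i)_{G_n}\lra\WK_{2i}(F_n)\]
has order $5^{O(n)}$. The ideal $I^{4\cdot5^n}$ is contained in the kernel of $\Omega\to\F_5[G/G_n]$. Since $X'(F_\infty)/5$ has dimension at most two, the source of the codescent map has $O(5^{2n})$ generators over $\Z_5$. Therefore $\WK_{2i}(F_n)/5^n$ has order $5^{O(n5^{2n})}$. As $\WK_{2i}(F_n)$ is finite, its $5^n$-torsion has the same order.
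\end{proof}

\begin{remark}
We do not prove Conjecture B for every $m$, nor the analogue of Theorem \ref{main} for curves with complex multiplication or for $X'(L)$. In the last two cases a positive proportion of the primes can be resonant for a single character, so Lemma \ref{oneprime} no longer suffices.

For $X'(L)$ over $F=\Q(\mu_p)$, some false Tate extensions must in fact be excluded. Let $\alpha=\beta/\bar\beta$ have valuation one at two primes of degree one which lie over distinct rational primes different from $p$. All conjugates of the roots of $\alpha$ have absolute value one, so $L=F(\mu_{p^\infty},\alpha^{1/p^\infty})$ is a CM field. The formula of Hachimori and Sharifi \cite[Theorem 4.1]{HS} then shows that $X'(L)$ has positive rank over $\Zp\ps{\Gal(L/F^{\rm cyc})}$, so that it is not pseudo-null.
\end{remark}

\begin{thebibliography}{99}\footnotesize

\bibitem{Bh} A. Bhave, Analogue of Kida's formula for certain strongly admissible extensions, J. Number Theory 122 (2007).

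\bibitem{CS} J. Coates and R. Sujatha, Fine Selmer groups of elliptic curves over $p$-adic Lie extensions, Math. Ann. 331 (2005), 809--839.

\bibitem{Cr} M. Crainic, On the perturbation lemma, and deformations, arXiv:math/0403266.

\bibitem{Cre} J. Cremona, \emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{DSMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{FW} B. Ferrero and L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, Ann. of Math. 109 (1979), 377--395.

\bibitem{HS} Y. Hachimori and R. Sharifi, On the failure of pseudo-nullity of Iwasawa modules, J. Algebraic Geom. 14 (2005), 567--591.

\bibitem{Im} H. Imai, A remark on the rational points of abelian varieties with values in cyclotomic $\Zp$-extensions, Proc. Japan Acad. 51 (1975), 12--16.

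\bibitem{Jha} S. Jha, Fine Selmer group of Hida deformations over non-commutative $p$-adic Lie extensions, Asian J. Math. 16 (2012).

\bibitem{KNS} D. Kundu, F. Nuccio and R. Sujatha, Structure of fine Selmer groups in abelian $p$-adic Lie extensions, Osaka J. Math. 61 (2024), 121--146.

\bibitem{LMO} J. Lagarias, H. Montgomery and A. Odlyzko, A bound for the least prime ideal in the Chebotarev density theorem, Invent. Math. 54 (1979), 271--296.

\bibitem{LLSWW} Y. H. J. Lam, Y. Liu, R. Sharifi, P. Wake and J. Wang, Generalized Bockstein maps and Massey products, arXiv:2004.11510.

\bibitem{Laz} M. Lazard, Groupes analytiques $p$-adiques, Publ. Math. IH\'ES 26 (1965).

\bibitem{LP} A. Lei and B. Palvannan, Codimension two cycles in Iwasawa theory and elliptic curves with supersingular reduction, arXiv:1806.07214.

\bibitem{Lim15} M. F. Lim, On the pseudo-nullity of the dual fine Selmer groups, Int. J. Number Theory 11 (2015).

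\bibitem{Lim} M. F. Lim, On the codescent of \'etale wild kernels in $p$-adic Lie extensions, arXiv preprint, 2021.

\bibitem{MNV} R. Meka, O. Nguyen and V. Vu, Anti-concentration for polynomials of independent random variables, arXiv:1507.00829.

\bibitem{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem{Oc} Y. Ochi, A remark on the pseudo-nullity conjecture for fine Selmer groups of elliptic curves, Comment. Math. Univ. St. Pauli 58 (2009).

\bibitem{Po} M. Pouzet, When is the orbit algebra of a group an integral domain? Proof of a conjecture of P. J. Cameron, Theor. Inform. Appl. 42 (2008); arXiv:0704.1548.

\bibitem{RS} A. Ray and R. Sujatha, Massey products and the Iwasawa theory of fine Selmer groups, arXiv:2508.17156.

\bibitem{RV} A. Razborov and E. Viola, Real advantage, ACM Trans. Comput. Theory 5 (2013).

\bibitem{Se66} J.-P. Serre, D\'ependance d'exponentielles $p$-adiques, S\'eminaire Delange--Pisot--Poitou 7 (1965/66), exp. 15.

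\bibitem{Se72} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, Invent. Math. 15 (1972), 259--331.

\bibitem{Se81} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem{Sh07} R. Sharifi, Massey products and ideal class groups, J. Reine Angew. Math. 603 (2007), 1--33.

\bibitem{Sh08} R. Sharifi, On Galois groups of unramified pro-$p$ extensions, Math. Ann. 342 (2008), 297--308.

\bibitem{Shk} S. Shekhar, Comparing the corank of fine Selmer group and Selmer group of elliptic curves, J. Ramanujan Math. Soc. 33 (2018).

\bibitem{Sm} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.

\bibitem{V02} O. Venjakob, On the structure theory of the Iwasawa algebra of a $p$-adic Lie group, J. Eur. Math. Soc. 4 (2002), 271--311.

\bibitem{V03} O. Venjakob, A non-commutative Weierstrass preparation theorem and applications to Iwasawa theory, J. Reine Angew. Math. 559 (2003), 153--191.

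\end{thebibliography}
\end{document}
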